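\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\eps{\varepsilon}
\def\dm{d_{\mathrm{min}}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\ecc}{\operatorname{ecc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\AllR}{\textup{\textsc{All-Reach}}}
\newcommand{\SomeR}{\textup{\textsc{Some-Reach}}}
\newcommand{\ListR}{\textup{\textsc{List-Reach}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Approximating Diameter and Min-Diameter: All or Nothing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The diameter of a graph and the min-diameter of a DAG can both be $\frac32$-approximated in truly subquadratic time. The standard evidence that $\frac32$ is optimal has been the Strong Exponential Time Hypothesis, whose refutation was announced in October 2026. We determine, with no hardness assumption, what beating such ratios is equivalent to.

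In unweighted directed graphs we prove a gap amplification theorem. A truly subquadratic $(\frac32-\eps)$-approximation for either diameter or DAG min-diameter gives truly subquadratic $(1+m^{-\delta})$-approximations for both, for some $\delta>0$. So the two problems have the same subquadratic approximation threshold, and it is either $1$ or $\frac32$. Likewise, the thresholds for radius and for all eccentricities are each either $1$ or $2$. For min-diameter in general graphs and for bichromatic min-diameter, beating the known lower bounds is equivalent to exact computation, on inputs whose answer is at most a small power of $m$. We also reduce directed diameter to DAG min-diameter at every ratio below $2$.

In undirected graphs we prove a converse to the lower bound of Roditty and Vassilevska Williams. The ratio $\frac32$ can be beaten in truly subquadratic time if and only if Orthogonal Vectors in moderate dimension can be solved in truly subquadratic time. The same holds for the ratio $\frac53$ for eccentricities and the ratio $2$ for $ST$-diameter.
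\end{abstract}

\section{Introduction}

Let $G$ be a directed graph with $n$ vertices and $m$ edges. Its \emph{diameter} is the maximum of $d(u,v)$ over all pairs of vertices. Its \emph{min-diameter}, introduced by Abboud, Vassilevska Williams and Wang~\cite{avw}, is the maximum of $\dm(u,v)=\min(d(u,v),d(v,u))$. Unlike the diameter, it can be finite in a directed acyclic graph (DAG). If the vertices are colored red and blue, the maximum of $\dm$ over red-blue pairs is the \emph{bichromatic min-diameter}~\cite{bkv}.

A search from every vertex computes all of these in $\Ot(mn)$ time, which is quadratic on sparse graphs. A central question in fine-grained complexity is how well they can be approximated in \emph{truly subquadratic} time, that is, in time $O(m^{2-\eps})$ for a constant $\eps>0$. We call the infimum of the achievable ratios the \emph{threshold} of the problem.

Lower bounds on thresholds have been derived from the Strong Exponential Time Hypothesis (SETH) through the Orthogonal Vectors problem (OV)~\cite{w05}. In OV we are given two lists of $N$ vectors in $\{0,1\}^d$ and must decide whether some vector of the first is orthogonal to some vector of the second. Two refutations of SETH have recently been announced~\cite{openai,claude}. They are not known to give a fast algorithm for OV (see~\cite{chukhin}), and nothing below depends on them. They do expose a weakness of the existing theory, whose reductions go in only one direction. A fast OV algorithm would remove the lower bounds without being known to improve any of these ratios, and a slightly better ratio was not known to lead to a much better one. In this paper we supply reductions in the missing directions.

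\subsubsection*{Diameter and Min-Diameter}

Diameter has a $\frac32$-approximation in $\Ot(m^{3/2})$ time~\cite{acim,rv,clrstv}, and a better ratio in truly subquadratic time would solve OV in truly subquadratic time~\cite{rv}. For min-diameter in DAGs, \cite{avw} proved the same lower bound and gave a near-linear time $2$-approximation. After progress on dense DAGs~\cite{dk}, Berger, Kaufmann and Vassilevska Williams~\cite{bkv} reached the ratio $\frac32$ in unweighted DAGs in time $O(m^{1.426}n^{0.288})$.

We show that any improvement of either ratio gives nearly exact algorithms for both problems. The link is the following reachability problem. We are given a DAG $H$ with $M$ vertices and edges in total, in which every path has at most $L$ edges, and two vertex sets $S,T$. A vertex of $S$ is \emph{complete} if it reaches every vertex of $T$. The problem $\AllR$ asks whether all vertices of $S$ are complete. We call it \emph{easy} if it can be solved in time $O(M^{2-\gamma}L^c)$ for some constants $\gamma>0$ and $c$.

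\begin{theorem}\label{thm:main}
The following are equivalent. Each of (a)--(c) asserts the existence of a constant $\eps>0$ and of algorithms running in time $O(m^{2-\eps})$.
\begin{enumerate}
\item[(a)] Min-diameter in unweighted DAGs has a $(\frac32-\eps)$-approximation.
\item[(b)] Diameter in unweighted directed graphs has a $(\frac32-\eps)$-approximation.
\item[(c)] Both problems have a $(1+m^{-\eps})$-approximation, even with integer edge weights in $[1,m^\eps]$.
\item[(d)] $\AllR$ is easy.
\end{enumerate}
In particular, the two unweighted problems have the same threshold, and it is either $1$ or $\frac32$.
\end{theorem}

Thus the $\frac32$-approximations of~\cite{clrstv,bkv} are optimal unless diameter can be computed almost exactly in truly subquadratic time. We know of no earlier result that bases the hardness of a constant approximation of diameter on the hardness of the nearly exact problem.

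The connection between the two problems extends to all ratios below $2$.

\begin{theorem}\label{thm:dag}
Given an unweighted directed graph $G$ and integers $D\ge2$ and $q\ge1$, one can construct in time $\Ot(mD^8)$ a DAG with edge weights in $\{1,q\}$ whose min-diameter is at least $q\cdot\min(\diam(G),2D)$, and is at most $qD+4$ whenever $\diam(G)\le D$.
\end{theorem}

For every fixed $k\ge2$, telling diameter at most $k$ from diameter at least $2k-1$ in unweighted directed graphs takes time $m^{k/(k-1)-o(1)}$ under the $k$-OV Hypothesis~\cite{rv,li,dw}. This hypothesis says that the version of OV with $k$ lists needs time $N^{k-o(1)}$. Taking $D=k$, and $q$ either a large constant or $1$, we obtain the following.

\begin{corollary}
Under the $k$-OV Hypothesis, approximating DAG min-diameter takes time $m^{k/(k-1)-o(1)}$ for every constant ratio below $2-\frac1k$ in weighted DAGs, and for every constant ratio below $\frac{2k-1}{k+4}$ in unweighted DAGs.
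\end{corollary}

So if the hypothesis holds for all $k$, the ratio $2$ of~\cite{avw} is the best possible in near-linear time.

\subsubsection*{General and Bichromatic Min-Diameter}

For min-diameter in general graphs, a sequence of papers~\cite{d19,cz,kirk} has led to a $3$-approximation in near-linear time. OV rules out ratios below $2$ in truly subquadratic time~\cite{avw,bkv}. For bichromatic min-diameter it rules out ratios below $2$ in DAGs and below $3$ in weighted graphs~\cite{bkv}. The hard instances all have constant answers, and on inputs with small answers we show that these three bounds stand or fall together with Theorem~\ref{thm:main}.

A \emph{low-diameter algorithm} is one that runs in time $O(m^{2-\eps})$ and is correct whenever the true answer is at most $m^\eps$, for some constant $\eps>0$. Edge weights are positive integers.

\begin{theorem}\label{thm:low}
Each of the following is equivalent to statements (a)--(d) of Theorem~\ref{thm:main}.
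\begin{enumerate}
\item[(e)] Some low-diameter algorithm $(2-\eps)$-approximates min-diameter in unweighted graphs.
\item[(f)] Some low-diameter algorithm $(2-\eps)$-approximates bichromatic min-diameter in unweighted DAGs.
\item[(g)] Some low-diameter algorithm $(3-\eps)$-approximates bichromatic min-diameter in weighted graphs.
\item[(h)] Low-diameter algorithms compute diameter, min-diameter and bichromatic min-diameter \emph{exactly} in weighted graphs.
\end{enumerate}
\end{theorem}

\subsubsection*{Radius and Eccentricities}

The \emph{eccentricity} of $u$ is $\ecc(u)=\max_v d(u,v)$, and the \emph{radius} is the smallest eccentricity. In directed graphs both have truly subquadratic $2$-approximations~\cite{avw,brsvw}. Again, no threshold lies strictly between $1$ and the known ratio.

\begin{theorem}\label{thm:radius}
If the radius of unweighted directed graphs has a truly subquadratic $(2-\eps)$-approximation for some $\eps>0$, then it has a truly subquadratic $(1+m^{-\delta})$-approximation for some $\delta>0$. The same is true for the problem of approximating all eccentricities.
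\end{theorem}

\subsubsection*{Undirected Graphs}

In undirected graphs the known ratios are $\frac32$ for diameter, $\frac53$ for all eccentricities, and $2$ for the \emph{$ST$-diameter} $\max_{u\in S,v\in T}d(u,v)$~\cite{clrstv,brsvw}. Each has a matching lower bound from OV~\cite{rv,avw,brsvw}. We prove that OV is the only obstacle to beating them. Call OV \emph{easy} if it can be solved in time $O(N^{2-\gamma}d^c)$ for some constants $\gamma>0$ and $c$. This is the negation of the moderate-dimension OV Hypothesis~\cite{gikw}.

\begin{theorem}\label{thm:undirected}
The following are equivalent. Each of (ii)--(iv) refers to undirected graphs, some constant $\eps>0$, and time $O(m^{2-\eps})$, and may be read either for unweighted or for weighted graphs.
\begin{enumerate}
\item[(i)] OV is easy.
\item[(ii)] Diameter has a $(\frac32-\eps)$-approximation.
\item[(iii)] All eccentricities have a $(\frac53-\eps)$-approximation.
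\item[(iv)] $ST$-diameter has a $(2-\eps)$-approximation.
\end{enumerate}
If they hold, then radius in weighted undirected graphs also has a truly subquadratic $(\frac32-\eps)$-approximation.
\end{theorem}

The closest earlier result is the completeness of OV for first-order properties, due to Gao, Impagliazzo, Kolokolova and Williams~\cite{gikw}. It covers the test of whether the diameter is at most $2$, but does not give an approximation algorithm for general graphs. Combining our reduction with their OV algorithm also yields an unconditional bound.

\begin{corollary}\label{cor:mild}
The diameter of a weighted undirected graph can be approximated within $\frac32-\Omega(1/\sqrt{\log m})$ in time $m^2/2^{\Omega(\sqrt{\log m})}$.
\end{corollary}

OV is the case $L=2$ of $\AllR$, so the statements of Theorem~\ref{thm:main} imply those of Theorem~\ref{thm:undirected}. We do not prove the converse, and we do not decide whether the statements in either list are true. We also do not know how to allow arbitrary weights in (c), or arbitrary answers in (h).

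\subsection{Preliminaries}

We work in the word RAM. Input graphs are weakly connected, so $n\le m+1$, and weights are positive integers polynomial in $n$. The notation $\Ot$ hides polylogarithmic factors. An $\alpha$-approximation of $Y$ lies in $[Y,\alpha Y]$; a number in $[Y/\alpha,Y]$ is as good, since we can multiply it by $\alpha$. Algorithms may be randomized, and we make their error probability inverse polynomial by taking medians of $O(\log n)$ runs.

Two variants of $\AllR$ have the same input. $\SomeR$ asks whether some vertex of $S$ is complete, and $\ListR$ asks for the list of complete vertices. ``Easy'' has the same meaning for them.

An instance is \emph{normal} if the vertices of $S$ are sources, the vertices of $T$ are sinks, every vertex lies on a path from $S$ to $T$, and every such path has at least two edges. We may assume this. Replace each vertex of $S$ by a new source pointing to it, and each vertex of $T$ by a new sink to which it points. Then delete the vertices that lie on no path from $S$ to $T$. A deleted source is not complete, and if a sink is deleted then no source is complete. This takes linear time and increases $L$ by $2$.

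In a normal instance, to add an \emph{in-tail} at $a\in S$ is to add a path $a_\ell\to\dots\to a_1\to a$ with $\ell$ new vertices. To add an \emph{out-tail} at $b\in T$ is to add a path $b\to b_1\to\dots\to b_\ell$. Only the new vertices are said to belong to the tail.

\subsection{Techniques}

The directed equivalences rest on two observations. First, a small distance bound can be unrolled into a shallow reachability instance, while a large distance can be estimated by sampling. Second, the known OV constructions~\cite{rv,avw,brsvw,bkv} can be rebuilt with an arbitrary shallow DAG in place of their layer of coordinates. Long paths, as used for instance in~\cite{bk}, then make the depth of this DAG negligible. Layered graphs were placed inside a lower bound for roundtrip diameter in~\cite{adlv}. We record the three lemmas that we use.

\begin{lemma}[Unrolling]\label{lem:unroll}
Let $G$ be a weighted directed graph and $\Delta\ge1$ an integer. In time $O(m\Delta)$ one can build a DAG whose paths have at most $\Delta$ edges and in which $(u,0)$ reaches $(v,\Delta)$ if and only if $d(u,v)\le\Delta$. The same holds with $\dm$ in place of $d$.
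\end{lemma}

\begin{proof}
The vertices are the pairs $(v,j)$ with $0\le j\le\Delta$. Add the edges $(v,j)\to(v,j+1)$, and the edges $(v,j)\to(v',j+w)$ for each edge $(v,v')$ of weight $w$, whenever both ends exist. For $\dm$, build this DAG for $G$ and for the reverse of $G$, and identify the two copies of layer $0$ and the two copies of layer $\Delta$. These layers consist of sources and sinks respectively, so no path changes copies.
\end{proof}

\begin{lemma}[Sampling]\label{lem:sample}
Let $G$ be a directed graph with weights at most $W$, and let $r\ge1$ be an integer. In time $\Ot(m+mn/r)$ one can compute, with high probability, lower estimates with additive error at most $rW$ for the diameter, for every eccentricity, and, if $G$ is a DAG, for the min-diameter. Infinite values are reported exactly.
\end{lemma}

\begin{proof}
Infinite values are found in linear time. A vertex has finite eccentricity exactly when its strong component is the only source component. A DAG has finite min-diameter exactly when consecutive vertices of a topological order are adjacent.

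Put each vertex in a set $X$ with probability $\min(1,4\ln n/r)$, and compute distances to and from $X$. Fix a shortest path for each pair $(u,v)$ with $d(u,v)<\infty$. With high probability, each fixed path with at least $r$ vertices has a vertex $x\in X$ among its last $r$ vertices. Then $d(u,x)\ge d(u,v)-rW$. Paths with fewer vertices have length below $rW$. So $\max_{x\in X}d(u,x)$ is the required estimate of $\ecc(u)$, and maximizing over $u$ estimates the diameter. In a DAG, $\dm(u,x)=d(u,x)$ for the vertex $x$ above, so $\max_{u}\max_{x\in X}\dm(u,x)$ estimates the min-diameter. (An empty maximum is $0$.)
\end{proof}

\begin{lemma}[Gap]\label{lem:gap}
Let $1\le\alpha<\beta\le3\alpha$ be constants and let $P$ be a graph parameter. Suppose that from a normal instance of $\AllR$ and an integer $\ell\ge L$ one can build, in time $\Ot(M\ell^{O(1)})$, a graph with $\Omega(M)$ edges such that $P\le\alpha\ell+L+6$ in the YES case and $P\ge\beta\ell$ in the NO case. If $P$ has a truly subquadratic $(\beta/\alpha-\eps)$-approximation on these graphs, then $\AllR$ is easy. If $P=O(\ell)$ in both cases, a low-diameter algorithm suffices.
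\end{lemma}

\begin{proof}
Let the approximation take time $O(m^{2-\eps})$, where we may assume $\eps<1$. Take $\ell=\lceil12L/\eps\rceil$. Since $L\ge2$, we have $(\beta/\alpha-\eps)(L+6)<12L\le\eps\alpha\ell$. Hence $(\beta/\alpha-\eps)(\alpha\ell+L+6)<\beta\ell$, and the approximation separates the two cases in time $\Ot(M^{2-\eps}L^{O(1)})$.

For the last claim, if $L\le M^{\eps/2}$ and $M$ is large, then $P=O(L)$ is at most the $\eps$-th power of the number of edges, so the low-diameter algorithm applies. If $L>M^{\eps/2}$, we search from every vertex of $S$ in time $O(M^2)=O(M^{2-\eps}L^2)$.
\end{proof}

The same proof applies to $\SomeR$, and to $\ListR$ when each vertex of $S$ has its own parameter.

\section{Diameter and min-diameter}

We first reduce $\AllR$ to approximating diameter and min-diameter in general graphs. We then pass to DAGs, and finally give the algorithm that closes the cycle of implications.

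\subsection{Lower bounds in general graphs}

\begin{proposition}\label{prop:diam}
From a normal instance of $\AllR$ one can build, in time $O(M\ell)$, an unweighted directed graph whose diameter is at most $2\ell+L+2$ in the YES case and at least $3\ell$ in the NO case.
\end{proposition}

\begin{proof}
Add to $H$ an in-tail at every vertex of $S$, an out-tail at every vertex of $T$, and a new path $f_0\to\dots\to f_\ell$. Add edges into $f_0$ from all vertices of $H$, of the out-tails, and from $f_1,\dots,f_\ell$. Add edges from $f_\ell$ to all vertices of $H$ and of the in-tails.

\paragraph*{YES case}
The distance from $x$ to $f_0$ is at most $\ell+1$ if $x$ is in an in-tail, and at most $1$ otherwise. The distance from $f_0$ to $y$ is at most $2\ell+1$ if $y$ is in an out-tail, and at most $\ell+1$ otherwise. So $d(x,y)\le2\ell+2$, unless $x$ is in the in-tail of some $a$ and $y$ is in the out-tail of some $b$. In that case $a$ reaches $b$ in $H$, and $d(x,y)\le2\ell+L$.

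\paragraph*{NO case}
Suppose that $a\in S$ does not reach $b\in T$ in $H$. A path from $a_\ell$ to $b_\ell$ starts with $\ell$ edges leading to $a$ and ends with $\ell$ edges leading from $b$. Between $a$ and $b$ it must leave $H$. It can return to $H$ only after traversing $f_0\to\dots\to f_\ell$. Its length is therefore at least $3\ell$.
\end{proof}

The next construction uses the cyclic layout of~\cite{bkv}. That layout relies on the symmetry of orthogonality, so we first make reachability symmetric.

\begin{proposition}\label{prop:mindiam}
From a normal instance of $\AllR$ and $\ell\ge L$ one can build, in time $O(M\ell)$, an unweighted directed graph whose min-diameter is at most $\ell+L+1$ in the YES case, at least $2\ell$ in the NO case, and always $O(\ell)$.
\end{proposition}

\begin{proof}
Build a DAG $H'$ with a source $c^-$ and a sink $c^+$ for each $c\in S\cup T$. It contains a copy of $H$ leading from the sources $a^-$ ($a\in S$) to the sinks $b^+$ ($b\in T$). It also contains a reversed copy of $H$ leading from the $b^-$ to the $a^+$. One more vertex has edges from all $a^-$ and to all $a^+$, and another has edges from all $b^-$ and to all $b^+$. Paths in $H'$ have at most $L$ edges, and every vertex reaches a sink. A source $c^-$ fails to reach a sink $e^+$ exactly when $\{c,e\}=\{a,b\}$ for some $a\in S$ that does not reach $b\in T$ in $H$.

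For each $c$, add a path $c^+=c_\ell\to c_{\ell-1}\to\dots\to c_0=c^-$. Add a vertex $z$ with an edge from every $c_1$ and an edge to every vertex of $H'$ that is not a source. Every vertex reaches $z$ within $L+\ell$ steps, and $z$ reaches every vertex within $\ell+1$ steps. So all distances are $O(\ell)$.

\paragraph*{YES case}
A pair that contains $z$ or an out-neighbor of $z$ has min-distance at most $L+\ell+1$. Any other pair has the form $c_i,e_j$, where we may assume $i\le j$. If $i=0$, go through $H'$ to $e_\ell$ and on to $e_j$, in at most $L+\ell$ steps. If $i\ge1$, the route $c_i,\dots,c_1,z,e_\ell,\dots,e_j$ has $(i-1)+2+(\ell-j)\le\ell+1$ edges.

\paragraph*{NO case}
Suppose that $a$ does not reach $b$ in $H$. A path from $a_0$ to $b_0$ ends with the $\ell$ edges from $b_\ell$ to $b_0$. Before it arrives at $b_\ell$, it must leave $H'$ through some sink $c_\ell$, and it takes at least $\ell$ steps to return to $H'$. So $d(a_0,b_0)\ge2\ell$. By symmetry $d(b_0,a_0)\ge2\ell$.
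\end{proof}

\subsection{From general graphs to DAGs}

To prove Theorem~\ref{thm:dag} we lay out copies of $G$ along a line. Copies that are far apart are joined by routes that follow walks in $G$. Copies that are close together have no room for such routes, so we join them through a \emph{spine} that ignores $G$. Each vertex carries two counters, $i$ and $j$, which control the cost of entering and of leaving the spine. They make the spine cheap for nearby copies and expensive for the two ends of the line.

\begin{proof}[Proof of Theorem~\ref{thm:dag}]
For each \emph{layer} $p\in\{0,\dots,D^2\}$ and each vertex $v$ of $G$, create a \emph{block} consisting of the vertices $(p,v,i,j)$, where $i,j$ are integers with
\begin{equation}\label{eq:label}
p/D\le i\le D,\qquad D-p/D\le j\le D.
\end{equation}
Order the blocks by $p$, breaking ties arbitrarily. Within a block, order the vertices by decreasing $j$ and then by increasing $i$. Put a spine vertex between every two consecutive blocks. All edges go forward in this order, and they are of three kinds.
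\begin{enumerate}
\item A \emph{regular} edge of weight $q$ joins $(p,v,i,j)$ to a later vertex $(p',v',i',j')$ whenever $i'\le i+1$, $j'\ge j-1$, and either $v'=v$ or $(v,v')$ is an edge of $G$.
\item An edge of weight $1$ joins each vertex with $i=D$ to the spine vertex just after its block. Another joins the spine vertex just before a block to each vertex of the block with $j=D$.
\item Edges of weight $1$ let each spine vertex reach every later one in at most two steps. For this we join all earlier spine vertices to the median one, join the median to all later ones, and recurse on both halves.
\end{enumerate}
There are $O(mD^8)$ edges of the first two kinds and $\Ot(nD^2)$ of the third.

\paragraph*{Upper bound}
Assume $\diam(G)\le D$, and let $x$ precede $y$. A block vertex with counters $(i,j)$ reaches the next spine vertex at cost $q(D-i)+1$, by raising its first counter within the block. It is reached from the previous spine vertex at cost $1+q(D-j)$, by lowering the second counter from $D$. So if $x$ or $y$ is on the spine, then $d(x,y)\le qD+3$. Otherwise write $x=(p,v,i,j)$ and $y=(p',v',i',j')$. There are three cases.

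If $x$ and $y$ share a block, pass through the counters $(\min(i',i+s),\max(j',j-s))$ for $s=1,2,\dots$ until $y$ is reached. Each step is a regular edge, and there are at most $D$ steps.

If they lie in different blocks and $p'-p<D$, then \eqref{eq:label} gives $i+j'>D-1$, and hence $i+j'\ge D$. The route through the spine costs at most $q(D-i)+4+q(D-j')\le qD+4$.

If $p'-p\ge D$, choose $v=v_0,v_1,\dots,v_D=v'$ such that each step follows an edge of $G$ or stays in place. For $0<s<D$, use the intermediate vertex $(p_s,v_s,i_s,j_s)$ with
\[
p_s=p+\lfloor s(p'-p)/D\rfloor,\qquad i_s=\min(D,i+s),\qquad j_s=\min(D,j'+D-s).
\]
Since $D\le p'-p\le D^2$, the layer increases by at least $1$ and at most $D$ in each step. Therefore $p_s/D\le p/D+s\le i+s$ and $D-p_s/D\le D-p'/D+(D-s)\le j'+D-s$, so these vertices exist. In each step the first counter rises by at most $1$ and the second falls by at most $1$. For the first and last steps this uses $j_1\ge D-1$ and $i_{D-1}\ge D-1$. We have found a path of $D$ regular edges.

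\paragraph*{Lower bound}
For vertices $u,v$ of $G$, consider a path from $(0,u,0,D)$ to $(D^2,v,D,0)$. If it avoids the spine, it projects to a walk from $u$ to $v$, so its weight is at least $q\cdot d_G(u,v)$. Otherwise it raises the first counter from $0$ to $D$ before its first spine vertex, and lowers the second counter from $D$ to $0$ after its last one. This takes at least $2D$ regular edges. There is no path in the opposite direction. Choosing $u,v$ at distance $\diam(G)$ finishes the proof.
\end{proof}

\subsection{A nearly exact algorithm}

\begin{proposition}\label{prop:alg}
Suppose that $\AllR$ can be solved in time $O(M^{2-\gamma}L^c)$, where $0<\gamma\le1$ and $c\ge0$. Let $\delta=\gamma/(3c+10)$. In time $\Ot(m^{2-\delta})$ one can do the following.
\begin{enumerate}
\item Compute the diameter, min-diameter or bichromatic min-diameter of a weighted directed graph exactly, or report that it exceeds $m^{3\delta}$.
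\item If all weights are at most $m^\delta$, compute a number in $[(1-m^{-\delta})Y,\,Y]$, where $Y$ is the diameter, or the min-diameter if the graph is a DAG.
\end{enumerate}
\end{proposition}

\begin{proof}
For each positive integer $\Delta\le m^{3\delta}$, apply Lemma~\ref{lem:unroll} and solve $\AllR$ from layer $0$ to layer $\Delta$. In the bichromatic case, take $S$ to be the red vertices of layer $0$ and $T$ the blue vertices of layer $\Delta$. The answer is YES exactly when the parameter is at most $\Delta$. The total time is $\Ot(m^{2-\gamma+3\delta(c+3)})=\Ot(m^{2-\delta})$.

For the second part, run the first. If it reports $Y>m^{3\delta}$, apply Lemma~\ref{lem:sample} with $r=\lfloor m^\delta\rfloor$. This takes time $\Ot(m^{2-\delta})$, and the error is at most $m^{2\delta}\le m^{-\delta}Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:alg} shows that (d) implies (c), with $\eps=\delta/2$. Clearly (c) implies (a) and (b). Proposition~\ref{prop:diam} and Lemma~\ref{lem:gap}, with $\alpha=2$ and $\beta=3$, show that (b) implies (d).

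To see that (a) implies (d), apply Theorem~\ref{thm:dag} to the graph of Proposition~\ref{prop:diam}, with $q=1$ and $D=2\ell+L+2$. The result is an unweighted DAG with $\Ot(M\ell^9)$ edges. Its min-diameter is at most $2\ell+L+6$ in the YES case and at least $\min(3\ell,2D)=3\ell$ in the NO case. Lemma~\ref{lem:gap} applies again.

Both thresholds are at most $\frac32$ by~\cite{clrstv,bkv}. If either is smaller, then (c) holds and both equal $1$.
\end{proof}

\section{Bichromatic min-diameter}

The next two constructions adapt the OV reductions of~\cite{bkv}. In both, the vertices of $S$ are red and all other vertices are blue.

\begin{proposition}\label{prop:bichdag}
From a normal instance of $\AllR$ and $\ell\ge L$ one can build, in time $O(M\ell)$, an unweighted DAG whose bichromatic min-diameter is at most $\ell+L$ in the YES case, at least $2\ell$ in the NO case, and always $O(\ell)$.
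\end{proposition}

\begin{proof}
Add an out-tail at every vertex of $T$ and a path $f_0\to\dots\to f_\ell$. Add edges from all of $S$ to $f_0$, and from $f_\ell$ to every vertex of $H$ outside $S$. The graph is acyclic, and every red vertex reaches every blue vertex within $2\ell+2$ steps.

\paragraph*{YES case}
A red vertex reaches the blue vertices outside the tails within $\ell+2\le\ell+L$ steps. It reaches those in the tails within $L+\ell$ steps, by going through $H$.

\paragraph*{NO case}
If $a$ does not reach $b$ in $H$, then every path from $a$ to $b_\ell$ traverses both $f_0\to\dots\to f_\ell$ and the out-tail of $b$. So $\dm(a,b_\ell)\ge2\ell$.
\end{proof}

\begin{proposition}\label{prop:bichw}
From a normal instance of $\AllR$ and $\ell\ge L$ one can build, in time $O(M)$, a weighted graph whose bichromatic min-diameter is at most $\ell+L$ in the YES case, at least $3\ell$ in the NO case, and always $O(\ell)$.
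\end{proposition}

\begin{proof}
Give weight $\ell$ to the edges of $H$ that leave $S$, and weight $1$ to the others. Add a vertex $z$, an edge of weight $1$ into $z$ from every vertex of $H$ outside $S\cup T$, and an edge of weight $\ell$ from $z$ to every vertex of $S$. Each blue vertex outside $T$ is within distance $\ell+1$ of each red vertex. Each $a\in S$ reaches each $b\in T$ through $z$ at cost at most $3\ell+L$.

\paragraph*{YES case}
Each $a\in S$ reaches each $b\in T$ inside $H$ at cost at most $\ell+L$.

\paragraph*{NO case}
Suppose that $a$ does not reach $b$ in $H$. The vertex $b$ is a sink, and a path from $a$ to $b$ must visit $z$. It pays $\ell$ to leave $a$, then $\ell$ to go from $z$ to some $a'\in S$, and then $\ell$ to leave $a'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
By Proposition~\ref{prop:alg}, (d) implies (h), and (h) implies (e), (f) and (g). Each of these three implies (d), by Lemma~\ref{lem:gap} and Propositions~\ref{prop:mindiam}, \ref{prop:bichdag} and~\ref{prop:bichw} respectively.
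\end{proof}

\section{Radius and eccentricities}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
Take a normal instance. Add an in-tail at every vertex of $S$ and an out-tail at every vertex of $T$. Add a vertex $z$ with edges $a\to z$ and $z\to a_\ell$ for all $a\in S$.

A vertex $a\in S$ reaches $z$, the in-tails and all of $H$ within $\ell+L+2$ steps, by going through $z$. If $a$ is complete, it also reaches the out-tails within $L+\ell$ steps, so $\ecc(a)\le\ell+L+2$. If $a$ does not reach $b\in T$ in $H$, then a path from $a$ to $b_\ell$ traverses an in-tail and an out-tail, so $\ecc(a)\ge2\ell$. In that case the vertices in the in-tail of $a$ also have eccentricity at least $2\ell$. Next, $\ecc(z)\ge2\ell$ always, since $z$ is at least that far from every $b_\ell$. All remaining vertices are unable to reach $z$.

So the radius is at most $\ell+L+2$ if some vertex of $S$ is complete, and at least $2\ell$ otherwise. By Lemma~\ref{lem:gap}, beating the ratio $2$ for radius makes $\SomeR$ easy, and beating it for all eccentricities makes $\ListR$ easy.

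Now argue as in Proposition~\ref{prop:alg}, with the same $\delta$. On the DAG of Lemma~\ref{lem:unroll}, $\SomeR$ decides whether the radius is at most $\Delta$, and $\ListR$ lists the vertices of eccentricity at most $\Delta$. This gives exact values up to $m^{3\delta}$. For larger values, Lemma~\ref{lem:sample} estimates every eccentricity, and hence the radius, with additive error at most $m^\delta$.
\end{proof}

\section{Undirected graphs}

The classical algorithms search from a random sample of vertices. They do better than their worst-case ratio unless both ends of a farthest pair are far from the sample. In that case each end has a large ball that contains few edges. We would like to use OV to test whether two such balls meet. This is not quite enough, since the two balls around the ends of a short path may leave a small part of it uncovered. We cover that part with Thorup--Zwick labels. Their stretch is large, but it applies only to the uncovered part.

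Testing whether balls intersect is a standard tool for distance oracles of small stretch~\cite{pr,ag}, and oracle techniques have also been applied to diameter in~\cite{krqv}. Here we turn the resulting estimate into a \emph{lower} bound on the distance, in a form that an OV algorithm can maximize over all pairs.

\subsection{Maximizing a sparse min-plus product}

For vectors $f,g$ whose entries are nonnegative integers or $\infty$, write $\langle f,g\rangle=\min_w(f(w)+g(w))$. Vectors are stored as lists of their finite entries. The next lemma combines standard hashing and blocking arguments; compare~\cite{gikw,avw,vw}.

\begin{lemma}\label{lem:maxmin}
Suppose that OV can be solved in time $O(N^{2-\gamma}d^c)$, where $0<\gamma\le1\le c$. Let $(f_u)$ and $(g_v)$ be two families of at most $N$ vectors. Suppose each vector has at most $Q$ finite entries, all bounded by $N^{O(1)}$. Then $\max_v\langle f_u,g_v\rangle$ can be computed for every $u$ in total time $\Ot(N^{2-\gamma/3}Q^{2c})$, with high probability.
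\end{lemma}

\begin{proof}
We run a binary search for all $u$ in parallel. In each round we are given numbers $\Delta_u$ and must decide, for each $u$, whether some $v$ has $\langle f_u,g_v\rangle>\Delta_u$.

For each finite entry $f_u(w)$, split the possibly empty integer interval $[0,\Delta_u-f_u(w)]$ into $O(\log N)$ dyadic intervals $I$, and put the pairs $(w,I)$ into a set $A_u$. For each finite entry $g_v(w)$, put $(w,I)$ into a set $B_v$ for each of the $O(\log N)$ dyadic intervals $I$ that contain $g_v(w)$. Then $\langle f_u,g_v\rangle>\Delta_u$ if and only if $A_u\cap B_v=\emptyset$. All these sets have size at most $Q'=O(Q\log N)$.

Map their elements independently and uniformly to $d=2Q'^2$ coordinates, and replace each set by the indicator vector of its image. Intersecting sets always give non-orthogonal vectors. A fixed disjoint pair gives orthogonal vectors with probability at least $\frac12$. After $O(\log N)$ repetitions, it therefore suffices to find all vectors in the first list that are orthogonal to some vector in the second.

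Split both lists into blocks of size $s=\lceil N^{1/3}\rceil$. For each pair of blocks, run the OV algorithm on the unmarked vectors of the first block and all vectors of the second. If it answers yes, compare the two blocks directly in time $O(s^2d)$ and mark every vector of the first that has an orthogonal partner. Each direct comparison marks a new vector, so there are at most $N$ of them. The time is $\Ot((N/s)^2s^{2-\gamma}d^c+Ns^2d)=\Ot(N^{2-\gamma/3}Q^{2c})$.
\end{proof}

\subsection{A lower estimate of the distance}

We use the Thorup--Zwick construction in the following form. The set $\Lambda(x)$ consists of the bunch of $x$ together with its pivots.

\begin{theorem}[\cite{tz}]\label{thm:tz}
Let $G$ be a connected weighted undirected graph and let $k\ge1$ be an integer. With high probability, in time $\Ot(kmn^{1/k})$ one can compute for every vertex $x$ a set $\Lambda(x)$ of $\Ot(kn^{1/k})$ vertices, together with their distances from $x$. For all $x,z$, some $w\in\Lambda(x)\cap\Lambda(z)$ satisfies $d(x,w)+d(w,z)\le(2k-1)\,d(x,z)$.
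\end{theorem}

Fix $k\ge3$, and let $\tau=2k-1$ and $K=\lceil m^{1/k}\rceil$. We prepare the graph in three steps.

\begin{enumerate}
\item Sample each edge with probability $\min(1,4\ln m/K)$, and let $X$ be the set of endpoints of the sampled edges. Run Dijkstra's algorithm from every vertex of $X$, in total time $\Ot(m^2/K)$. Let $p(u)$ be a vertex of $X$ nearest to $u$, and let $h(u)=d(u,p(u))$.

\item Let $B(u)=\{x: d(u,x)<h(u)\}$, and let $B^+(u)$ consist of $u$, $B(u)$ and the neighbors of $B(u)$. For $x\in B^+(u)$, let $d_u(x)$ be the length of a shortest path from $u$ to $x$ whose vertices, except possibly the last, lie in $B(u)$.

Order the edges by the distance from $u$ to their nearer endpoint. With high probability one of the first $K$ is sampled, so fewer than $K$ edges touch $B(u)$. Hence $|B^+(u)|\le K$, and a truncated search computes all values $d_u(x)$ in time $\Ot(K)$.

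\item Apply Theorem~\ref{thm:tz}, and define
\[
\varphi_u(w)=\min\{d_u(x)+d(x,w): x\in B^+(u),\ w\in\Lambda(x)\}.
\]
This vector has $\Ot(km^{2/k})$ finite entries. Let $f_u$ be the concatenation of the vector $\tau\varphi_u$ and the vector obtained by adding $(\tau-1)h(u)$ to every entry of $\varphi_u$.
\end{enumerate}

Our estimate is $\lambda(u,v)=\langle f_u,f_v\rangle/\tau$. Writing $\sigma=\langle\varphi_u,\varphi_v\rangle$ and $\eta=h(u)+h(v)$, we have
\begin{equation}\label{eq:lambda}
\lambda(u,v)=\min\left(\sigma,\ \frac{\sigma+(\tau-1)\eta}{\tau}\right).
\end{equation}
For $\mu>0$ define
\[
\rho_\mu=1+\frac{\tau-1}{1+\mu(\tau-1)}<1+\frac1\mu.
\]

\begin{lemma}\label{lem:lambda}
For all vertices $u,v$ the following hold.
\begin{enumerate}
\item $\lambda(u,v)\le d(u,v)$.
\item If $Y\le d(u,v)$, $\lambda(u,v)\le E$ and $h(u)+h(v)\ge\mu(Y-E)$, then $Y\le\rho_\mu E$.
\end{enumerate}
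\end{lemma}

\begin{proof}
Fix a shortest path from $u$ to $v$. Let $P_u$ be its prefix up to and including the first vertex outside $B(u)$, or the whole path if there is no such vertex. Every $x\in P_u$ lies in $B^+(u)$ and has $d_u(x)=d(u,x)$. Define the suffix $P_v$ symmetrically.

Suppose that $P_u$ and $P_v$ share a vertex $x$. Theorem~\ref{thm:tz} with $z=x$ shows that $x\in\Lambda(x)$. Hence $\lambda(u,v)\le\sigma\le d(u,v)$.

Otherwise $P_u$ ends at some $x\notin B(u)$, and $P_v$ starts at a later vertex $z\notin B(v)$. Then $d(x,z)\le d(u,v)-\eta$. By Theorem~\ref{thm:tz},
\[
\sigma\le d(u,x)+\tau\, d(x,z)+d(z,v)\le d(u,v)+(\tau-1)(d(u,v)-\eta).
\]
So the second term in \eqref{eq:lambda} is at most $d(u,v)$. This proves the first part.

For the second part, $\sigma$ is the length of a walk from $u$ to $v$, so $\sigma\ge Y$. By \eqref{eq:lambda}, either $E\ge Y$ or $\tau E\ge Y+\mu(\tau-1)(Y-E)$. The latter rearranges to $Y\le\rho_\mu E$.
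\end{proof}

\subsection{The equivalence}

\begin{proof}[Proof of Theorem~\ref{thm:undirected}]
Assume that OV is easy, with constants $0<\gamma\le1\le c$. Take $k=\lceil(12c+3)/\gamma\rceil$. For any vertex set $T$, Lemma~\ref{lem:maxmin} computes
\[
F_T(u)=\max_{v\in T}\lambda(u,v)
\]
for all $u$ in time $\Ot(m^{2-\gamma/3+4c/k})\le\Ot(m^{2-1/k})$. The preparation and all searches below fit within the same bound. We write $F$ for $F_T$ when $T$ contains all vertices. Each estimate $E$ below is at most the true value, by the first part of Lemma~\ref{lem:lambda}.

\paragraph*{Diameter}
Output the largest of the values $\ecc(x)$ for $x\in X$ and $F(u)$ for all $u$. Call it $E$, and let $Y=d(u,v)$ be the diameter. Then $E\ge d(p(u),v)\ge Y-h(u)$, and likewise $E\ge Y-h(v)$. Lemma~\ref{lem:lambda} applies with $\mu=2$, so the ratio is at most $\rho_2<\frac32$.

\paragraph*{Eccentricities}
For each $u$ output
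\[
E(u)=\max\Big(F(u),\ \max_{x\in X}d(u,x),\ \ecc(p(u))-h(u)\Big).
\]
The last term is at most $\ecc(u)$ by the triangle inequality. Let $Y=\ecc(u)=d(u,v)$. The second term gives $E(u)\ge Y-h(v)$, and the third gives $E(u)\ge Y-2h(u)$. Lemma~\ref{lem:lambda} applies with $\mu=\frac32$, so the ratio is at most $\rho_{3/2}<\frac53$.

\paragraph*{$ST$-diameter}
For each $x\in X$, search from a nearest vertex of $S$ and from a nearest vertex of $T$. Let $E$ be the largest of the $S$--$T$ distances found and the values $F_T(u)$ for $u\in S$. Let $Y=d(u,v)$ be the $ST$-diameter, with $u\in S$ and $v\in T$. The vertex of $S$ chosen for $p(u)$ is within distance $2h(u)$ of $u$, so $E\ge Y-2h(u)$. Likewise $E\ge Y-2h(v)$. Lemma~\ref{lem:lambda} applies with $\mu=1$, so the ratio is at most $\rho_1<2$.

\paragraph*{Radius}
Let $R$ be the radius, and let $u$ minimize the estimate $E(u)$ above, so that $E(u)\le R$. Compute $\ecc(u)=d(u,v)$, and output the smallest value $Y$ among $\ecc(u)$ and $\ecc(x)$ for $x\in X$. Clearly $Y\ge R$. The three terms of $E(u)$ give $\lambda(u,v)\le R$, $h(v)\ge Y-R$ and $h(u)\ge Y-R$. Lemma~\ref{lem:lambda}, with $E=R$ and $\mu=2$, gives $Y\le\rho_2R$.

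\medskip
The converse implications are the reductions of~\cite{rv,avw,brsvw}. We recall them to make the dependence on the dimension explicit. Let $A,B$ be an OV instance with no zero vector, and let $I$ be the set of coordinates. Join each vector to the coordinates where it is $1$.

For (ii), add adjacent vertices $x,y$. Join $x$ to all of $A\cup I$ and $y$ to all of $B\cup I$. The diameter is $3$ if there is an orthogonal pair, and at most $2$ otherwise.

For (iii) and (iv), instead add a vertex joined to all of $A$, a vertex joined to all of $I$, and a pendant neighbor for each $b\in B$. Then $d(a,b)$ is $4$ for orthogonal pairs and $2$ for other pairs, which handles (iv) with $S=A$ and $T=B$. Also, $\ecc(a)$ is $5$ if $a$ has an orthogonal partner and $3$ otherwise, which handles (iii).

These graphs are unweighted and have $O(Nd)$ edges. So each of (ii)--(iv) solves OV in time $O(N^{2-\eps}d^2)$.
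\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mild}]
Given two families of sets of total size $M$, one can decide whether they contain a disjoint pair in time $M^2/2^{\Omega(\sqrt{\log M})}$~\cite{gikw}. The diameter algorithm needs only $\max_{u,v}\lambda(u,v)$. We find it by binary search on a single value $\Delta$, applying this algorithm to the sets $A_u,B_v$ from the proof of Lemma~\ref{lem:maxmin}. Their total size is $\Ot(m^{1+2/k})$ for $k\le\log m$.

Take $k=\lceil C\sqrt{\log m}\rceil$ for a large constant $C$. Then both this step and the $\Ot(m^{2-1/k})$ preparation take time $m^2/2^{\Omega(\sqrt{\log m})}$. The ratio is $\rho_2=\frac32-\frac1{8k-6}$.
\end{proof}

\end{document}
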